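\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{sublemma}{}[theorem]

\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\GF}{GF}
\DeclareMathOperator{\PG}{PG}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cU}{\mathcal U}
\newcommand{\bF}{\mathbb F}

\title[Cocircuit covers and uniform minors]{Cocircuit covers in matroids excluding a uniform minor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove a conjecture of Bonamy, Kardo\v{s}, Kelly, Nelson, and Postle on binary matroids in a form that needs no representation: every simple triangle-free matroid with no $U_{a,b}$-minor and no rank-$n$ independent flat is a union of boundedly many cocircuits. The main step is a structure theorem. With or without triangles, such a matroid is a union of boundedly many cocircuits and flats representable over fields of bounded order, and it has a representable flat of linear rank.
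\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

The \emph{critical number} of a simple matroid represented over $\GF(q)$ is the least codimension of a subspace that contains none of the representing vectors. Bonamy, Kardo\v{s}, Kelly, Nelson, and Postle~\cite{BKKNP} proposed the following analogue of the Gy\'arf\'as--Sumner Conjecture.

\begin{conjecture}\label{conj:binary}
For each integer $n\ge2$, the simple triangle-free binary matroids with no rank-$n$ independent flat have bounded critical number.
\end{conjecture}

They verified it for $n\le3$ and showed that it fails if the Fano plane is excluded in place of the triangle. Nelson and Nomoto settled the case $n=4$ in~\cite{NNo-I4}. In~\cite{NNo-I1t} they posed a stronger conjecture and proved its first case.

The critical number of a binary matroid is the least number of cocycles that cover it, so it is at most the least number of cocircuits that cover it. The latter parameter is defined for every loopless matroid. We bound it assuming only that a uniform minor is excluded.

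\begin{theorem}\label{thm:main}
For all integers $1\le a\le b$ and $n\ge2$, there is an integer $K_{\ref{thm:main}}(a,b,n)$ such that every simple triangle-free matroid with no $U_{a,b}$-minor and no rank-$n$ independent flat is a union of at most $K_{\ref{thm:main}}(a,b,n)$ cocircuits.
\end{theorem}

Conjecture~\ref{conj:binary} is the case $(a,b)=(2,4)$. In general, the matroids in Theorem~\ref{thm:main} are not assumed to be representable over any field, and most of our work goes into finding representations.

As $U_{a,b}$ is a minor of $U_{s,2s}$ for $s=\max\{2,a,b-a\}$, it is enough to exclude $U_{s,2s}$. Write $\cB(s)$ for the class of matroids with no $U_{s,2s}$-minor, and $\cB(s,n)$ for its simple members with no rank-$n$ independent flat. With $s$ fixed, a matroid is \emph{tame} if it is representable over a field of order less than $2s$. Theorem~\ref{thm:main} rests on the next result, which allows triangles.

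\begin{theorem}\label{thm:structure}
For all integers $s,n\ge2$, there is an integer $K=K_{\ref{thm:structure}}(s,n)$ such that every $M\in\cB(s,n)$ is a union of at most $K$ sets, each of which is a cocircuit or a tame flat. Moreover, $M$ has a tame flat of rank at least $r(M)/K$.
\end{theorem}

The closest earlier result is due to Ge~\cite[Theorem~1.5]{Ge}, who showed that every matroid of large enough rank in $\cB(s)$ has a tame flat of a prescribed rank $t$. He used it to extend the unavoidable-flats theorem of Geelen, Kroeker, and Nelson~\cite{GKN} to $\cB(s)$. His key step~\cite[Lemma~3.1]{Ge} makes an extremal choice of field order, contracts until a projective geometry spans, applies a structural result of Geelen and Nelson~\cite{GN17}, and pulls a representable flat back to the original matroid. We adopt this strategy.

The new difficulty is that a flat of bounded rank says nothing about covering the whole matroid. We need representable flats of bounded \emph{corank}, and these do not embed in any minor of bounded rank. Lemma~\ref{lem:glue} constructs them by gluing together the representations of many small minors. The gluing needs connectivity that survives contraction. This is supplied by Lemma~\ref{lem:round-cover}, which holds for all matroids with no large independent flat. We make no attempt to optimize constants, and we do not know whether Theorem~\ref{thm:main} holds without the excluded minor.

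Section~\ref{sec:prelim} collects the results we quote and proves Lemma~\ref{lem:round-cover}. Section~\ref{sec:glue} contains the gluing argument, and Section~\ref{sec:critical} treats representable matroids. Theorems~\ref{thm:main} and~\ref{thm:structure} are proved in Section~\ref{sec:proofs}. Section~\ref{sec:consequences} gives two consequences, one of which is the conjecture of Nelson and Nomoto.

\section{Preliminaries}\label{sec:prelim}

Our terminology is that of Oxley~\cite{Oxley}, and all matroids are finite. We often identify a flat $F$ with $M|F$. Its \emph{corank} is $r(M)-r(F)$. Every cocircuit of $M|F$ is the intersection of $F$ with a cocircuit of $M$. The class $\cB(s,n)$ is closed under taking flats. We write $\tau_a(M)$ for the least number of sets of rank at most $a$ that cover $M$. By the Scum Theorem~\cite[Theorem~3.3.1]{Oxley}, each minor of $M$ is a spanning restriction of some $M/C$.

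The first part of the next theorem is due to Geelen and Kabell~\cite{GK}; see also~\cite{GN15}. The second is a direct consequence of a theorem of Nelson~\cite[Theorem~1.1]{N15}.

\begin{theorem}\label{thm:growth}
Let $s,g\ge2$ be integers and let $q$ be a prime power. Every $M\in\cB(s)$ satisfies $\tau_{s-1}(M)\le4^{s\,r(M)}$. Moreover, there is a constant $c$ such that $\tau_{s-1}(M)\le c(q-\frac12)^{r(M)}$ whenever $M\in\cB(s)$ has rank at least two and has no $\PG(g-1,q')$-minor with $q'\ge q$.
\end{theorem}

We also need the following two facts from Ge~\cite[Proposition~2.3 and Corollary~2.7]{Ge}.

\begin{theorem}\label{thm:ge}
Let $s,n,g\ge2$. No member of $\cB(s)$ has a $\PG(s-1,q)$-minor with $q\ge2s$. The members of $\cB(s,n)$ with no rank-$g$ projective geometry minor have bounded rank.
\end{theorem}

An \emph{elementary projection} of a matroid is obtained by extending it by one element and contracting that element. An \emph{elementary lift} is the reverse operation. The next theorem is due to Geelen and Nelson~\cite[Theorem~1.1]{GN17}.

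\begin{theorem}\label{thm:perturb}
For all integers $s,g\ge2$, there is an integer $k$ with the following property. If $M\in\cB(s)$ has a $\PG(r(M)-1,q)$-restriction and no $\PG(g-1,q')$-minor with $q'>q$, then a sequence of at most $k$ elementary lifts and projections turns $M$ into a $\GF(q)$-representable matroid.
\end{theorem}

Geelen and Whittle~\cite[Theorem~1.1]{GW} proved the following.

\begin{theorem}\label{thm:unique}
A $3$-connected $\GF(q)$-representable matroid with a $\PG(2,q)$-minor has a unique $\GF(q)$-representation, up to row operations, column scaling, and field automorphisms.
\end{theorem}

Finally, we use a combination of the Balog--Szemer\'edi Theorem~\cite{BS} and Ruzsa's version of Freiman's Theorem~\cite{Ruzsa}.

\begin{theorem}\label{thm:bsg}
For each prime $p$ and $\varepsilon>0$, there is $c>0$ with the following property. If a nonempty finite subset $A$ of a vector space over $\GF(p)$ has at least $\varepsilon|A|^3$ solutions to $x+y=x'+y'$, then some subspace $U$ satisfies $|U|\le|A|/c$ and $|U\cap A|\ge c|A|$.
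\end{theorem}

\subsection{Independent flats and round flats}

A matroid $M$ is \emph{$d$-round} if each of its cocircuits has rank at least $r(M)-d$. This condition, which appears in~\cite{N14}, is preserved by contraction and simplification.

The next proof is a randomized version of the doubling argument of Nelson and Norin~\cite{NN} and Ge~\cite[Lemma~2.6]{Ge}. Contracting a set $T$ creates parallel pairs, but a flat skew to $T$ contains at most one element of each pair.

\begin{lemma}\label{lem:round-piece}
For each integer $n\ge2$, there are $c>0$ and $d$ with the following property. Let $M$ be a simple matroid with no rank-$n$ independent flat, let $\cF$ be a set of fewer than $n$ flats, and suppose that $R=E(M)-\bigcup\cF$ is nonempty. Then there is a flat $U$ with $|U\cap R|\ge c|R|$ such that either $U$ is $d$-round or some member of $\cF$ is a flat of corank at most $n$ in $U$.
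\end{lemma}
\begin{proof}
A flat of rank at most $n$ is $n$-round. So we may assume that $|\cl(F\cup T)\cap R|<|R|/(2n^2)$ whenever $F\in\cF\cup\{\emptyset\}$ and $|T|\le n$.

Choose $x_1,\dots,x_n$ from $R$ uniformly and independently. With probability at least $1/2$, no $x_i$ is spanned by the other $x_j$ together with a member of $\cF\cup\{\emptyset\}$. In this event the $x_i$ form an independent set, so they span a further element $z$. By exchange, $z$ lies in no member of $\cF$, so $z\in R$. Hence, for some $j$ with $2\le j\le n$, at least $2^{-n-1}|R|^j$ tuples in $R^j$ form a $(j+1)$-element circuit with a further element of $R$.

For $K\subseteq R$, say that a tuple $T\in K^{j-1}$ \emph{doubles} $x\in K$ if $x$ is a nonloop of $M/T$ that is parallel in $M/T$ to another element of $K$. A tuple in $K^j$ is \emph{good} if each entry is doubled by the remaining entries. Let $\beta=2^{-n-3}/n$. Starting from $K=R$, repeatedly delete an element $x$ that is doubled by fewer than $\beta|R|^{j-1}$ tuples.

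Such a deletion destroys fewer than $j\beta|R|^{j-1}$ good tuples that contain $x$. If it destroys another good tuple, then that tuple has an entry $y$ whose parallel class, after the remaining entries $T$ are contracted, meets $K$ in $\{x,y\}$. Here $T$ doubles $x$ and determines $y$, so there are fewer than $j\beta|R|^{j-1}$ of these tuples too. At least $2^{-n-2}|R|^j$ good tuples therefore survive the whole process. The final set $K$ satisfies $|K|\ge2^{-n-2}|R|$, and each of its elements is doubled by at least $\beta|K|^{j-1}$ tuples.

Let $\theta=\beta/(2n)$, and define $\lambda>1$ by $\lambda^{2n}=1+\beta/2$. Let $F_0$ be a flat of least rank with $|F_0\cap K|\ge\theta|K|$, and let $\rho=r(F_0)$.

\begin{sublemma}\label{cl:decay}
Every flat $Y$ satisfies $|Y\cap K|\le\lambda^{2(r(Y)-\rho+n)}|K|$.
\end{sublemma}

This is trivial when $r(Y)\ge\rho-n$, and we use downward induction on $r(Y)$. Suppose that $r(Y)<\rho-n$, and choose $T\in K^{j-1}$ at random. By the choice of $\rho$, each entry of $T$ is spanned by $Y$ and the earlier entries with probability less than $\theta$. So $T$ is independent in $M/Y$ with probability more than $1-\beta/2$. Hence some such $T$ doubles at least $\beta|Y\cap K|/2$ elements of $Y\cap K$. Since $(M/T)|Y=M|Y$ is simple, the partners of these elements are distinct and lie outside $Y$. Thus $Y'=\cl(Y\cup T)$ satisfies $|Y'\cap K|\ge\lambda^{2n}|Y\cap K|$ and $r(Y)<r(Y')\le r(Y)+n$. Applying the induction hypothesis to $Y'$ proves~\ref{cl:decay}.

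Choose a flat $U\subseteq F_0$ that maximizes $\lambda^{-r(U)}|U\cap K|$. Then
\[
\theta\lambda^{r(U)-\rho}|K|\le|U\cap K|\le\lambda^{2(r(U)-\rho+n)}|K|.
\]
It follows that $\lambda^{\rho-r(U)}\le2/\theta$, and so $|U\cap K|\ge\theta^2|K|/2$. By maximality, each hyperplane of $U$ contains at most $|U\cap K|/\lambda$ elements of $K$. So each cocircuit of $U$ contains at least $(1-1/\lambda)\theta^2|K|/2$ elements of $K$. By~\ref{cl:decay}, its rank is at least $\rho-d\ge r(U)-d$, where $d$ depends only on $n$.
\end{proof}

\begin{lemma}\label{lem:round-cover}
For each integer $n\ge2$, there is an integer $d=d_{\ref{lem:round-cover}}(n)$ such that every simple matroid with no rank-$n$ independent flat is a union of fewer than $n$ flats, each of which has a $d$-round flat of corank at most $d$.
\end{lemma}
\begin{proof}
Take $c$ from Lemma~\ref{lem:round-piece}, and let $\eta=c/n$ and $\cF_1=\emptyset$. Suppose that $i\le n$, that $\cF_i$ is a set of fewer than $i$ flats, and that $R_i=E(M)-\bigcup\cF_i$ is nonempty. Let $U_i$ be given by Lemma~\ref{lem:round-piece}. Enlarge each $F\in\cF_i\cup\{U_i\}$ to a flat $F'$ as follows: while some set of at most $n$ elements, together with the current flat, spans at least $\eta|R_i|$ new elements of $R_i$, add that set and take the closure. This raises the rank by at most $n/\eta$. Let $\cF_{i+1}$ consist of the flats $F'$.

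If some $R_i$ with $i\le n$ is empty, then $\cF_i$ is the required cover for a suitable $d$. Suppose otherwise. For $i=n+1,\dots,1$, we construct an independent flat $S_i$ of size $n+1-i$ that is skew to each member of $\cF_i$. The existence of $S_1$ is then a contradiction.

Let $S_{n+1}=\emptyset$, and suppose that $S=S_{i+1}$ has been constructed. For $F\in\cF_i\cup\{U_i\}$, the set $S$ is skew to $F'$, so $\cl(F\cup S)\cap F'=F$. By the construction of $F'$,
\begin{equation}\label{eq:light}
|R_i\cap(\cl(F\cup S)-F)|<\eta|R_i|.
\end{equation}
The elements of $U_i$ are pairwise nonparallel nonloops of $M/S$. So~\eqref{eq:light}, with $F=U_i$, shows that fewer than $\eta|R_i|$ of them are parallel in $M/S$ to another element of $R_i$. Since $|U_i\cap R_i|\ge n\eta|R_i|$, there is an element $x\in U_i\cap R_i$ that has no such partner and lies in no $\cl(F\cup S)$ with $F\in\cF_i$.

The set $S_i=S\cup\{x\}$ is independent and is skew to each member of $\cF_i$. An element of $\cl(S_i)-S_i$ would be parallel to $x$ in $M/S$. By the choice of $x$, it could lie neither in $R_i$ nor in a member of $\cF_i$. Hence $S_i$ is a flat.
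\end{proof}

\section{Representable flats of small corank}\label{sec:glue}

In this section, contracted elements are retained as loops. For a field $\bF$ and a subspace $Z$ of $\bF^E$, we say that $Z$ \emph{represents} the matroid of any matrix with row space $Z$. For $Y\subseteq E$, let $Z[Y]$ be the space of vectors in $Z$ that vanish on $Y$. If $Z$ represents $M$, then $Z[Y]$ represents $M/Y$. A scaling of coordinates that preserves $Z$ is constant on each component of $M$.

The following lemma turns a projective geometry minor into a representable flat whose rank may be arbitrarily large. Assembling a representation from uniquely representable minors is a familiar device; see, for example,~\cite{GGW}.

\begin{lemma}\label{lem:glue}
Let $M$ be $d$-round, and let $D_0$ be a flat of corank $m\ge2d+3$ such that $M/D_0$ has a $\PG(m-1,q)$-restriction. If $M/D$ is $\GF(q)$-representable for every flat $D\subseteq D_0$ with $r(D)\ge r(D_0)-3$, then $M|D_0$ is $\GF(q)$-representable.
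\end{lemma}
\begin{proof}
Let $E=E(M)$ and $\bF=\GF(q)$. The \emph{depth} of a flat $Y\subseteq D_0$ is $r(D_0)-r(Y)$. For each such $Y$, the simplification of $M/Y$ is $3$-connected. Indeed, neither side of a $1$- or $2$-separation would span, so both sides would contain cocircuits, and $d$-roundness would force the rank to be at most $2d+1$.

Fix $Z_0\subseteq\bF^E$ representing $M/D_0$. A \emph{chart} for a flat $Y\subseteq D_0$ is a subspace $Z\subseteq\bF^E$ with $Z[Y]=Z$ and $Z[D_0]=Z_0$ such that, for each flat $Y'$ with $Y\subseteq Y'\subseteq D_0$,
\begin{itemize}
\item $\dim Z[Y']=r(M)-r(Y')$, and
\item $Z[Y']$ represents $M/Y'$ if $Y'$ has depth at most three.
\end{itemize}
Note that $Z[Y']$ is then a chart for $Y'$. A \emph{rescaling} multiplies the coordinates in $D_0$ by nonzero scalars and fixes all other coordinates. It takes charts to charts.

\begin{sublemma}\label{cl:rigid}
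Let $Z$ be a chart for $Y$, and let $u\in D_0-Y$. Some vector of $Z$ is nonzero at $u$, and every rescaling that preserves $Z$ has factor $1$ at $u$.
\end{sublemma}

To see this, take a flat $Y'\supseteq Y$ of depth one that avoids $u$. The space $Z[Y']$ represents $M/Y'$, in which $u$ lies in the same component as $E-D_0$. This gives both assertions.

\begin{sublemma}\label{cl:chart}
Every flat $Y\subseteq D_0$ has a chart, and any two charts for $Y$ differ by a rescaling.
\end{sublemma}

We use induction on the depth. Suppose first that it is at most three, and let $Z$ represent $M/Y$. By Theorem~\ref{thm:unique}, applied to $M/D_0$, a field automorphism and a scaling of coordinates make $Z[D_0]=Z_0$. So $Y$ has a chart. By the same theorem, applied to $M/Y$, two charts differ by an automorphism $\varphi$ followed by a scaling, and this composition preserves $Z_0$. Since $M/D_0$ has a $(q+1)$-point line, $\varphi$ fixes every cross-ratio and is therefore the identity. The scaling is then constant on $E-D_0$, so it may be taken to be a rescaling.

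Now suppose that $Y$ has depth at least four. By a \emph{point} we mean a flat $P$ with $Y\subseteq P\subseteq D_0$ and $r(P)=r(Y)+1$. We write $PP'$ for $\cl(P\cup P')$, and similarly for three points. Choose a chart $Z_P$ for each point $P$. By induction, a rescaling takes $Z_P[PP']$ to $Z_{P'}[PP']$. By~\ref{cl:rigid}, its factor $c_u(P,P')$ at each $u\in D_0-PP'$ is uniquely determined. Comparing charts for $PP'P''$ gives
\begin{equation}\label{eq:cocycle}
c_u(P,P'')=c_u(P,P')\,c_u(P',P'')\qquad\text{whenever }u\notin PP'P''.
\end{equation}

Fix $u\in D_0-Y$, and choose points $Q_1,Q_2,Q_3$ with $r(Q_1Q_2Q_3\cup\{u\})=r(Y)+4$. If $u\notin PP'$, then $u\notin PP'Q_i$ for some $i$, since otherwise $\cl(PP'\cup\{u\})$ would contain all three $Q_i$. For a point $P$ avoiding $u$, choose $i$ with $u\notin PQ_i$, and let
\[
\gamma_u(P)=c_u(P,Q_i)\,c_u(Q_i,Q_1).
\]
We check that another admissible index $j$ gives the same value. If $u\notin PQ_iQ_j$, this follows from~\eqref{eq:cocycle}. Otherwise $P\subseteq\cl(Q_iQ_j\cup\{u\})$. The third index $l$ then satisfies $u\notin PQ_iQ_l$ and $u\notin PQ_jQ_l$, so $i$ and $j$ both give the same value as $l$.

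By~\eqref{eq:cocycle}, we have $\gamma_u(P)=c_u(P,P')\gamma_u(P')$ whenever $u\notin PP'$. So, after rescaling each $Z_P$ by the factors $\gamma_u(P)$, we have
\[
Z_P[PP']=Z_{P'}[PP']\qquad\text{for all points }P,P'.
\]

Fix distinct points $P_1,P_2$, and let $Z=Z_{P_1}+Z_{P_2}$. The two summands are distinct by~\ref{cl:rigid} and have a common hyperplane, so $\dim Z=r(M)-r(Y)$. If $P\not\subseteq P_1P_2$, then $Z_P[PP_1]$ and $Z_P[PP_2]$ are hyperplanes of $Z_P$ that lie in $Z$. They are distinct by~\ref{cl:rigid}, so $Z_P\subseteq Z$. If $P\subseteq P_1P_2$ and $P\ne P_1$, the same argument applies with $P_2$ replaced by a point not contained in $P_1P_2$. Thus $Z_P\subseteq Z[P]$ for every $P$. As $Z[P]\ne Z$ by~\ref{cl:rigid}, equality holds, and so $Z$ is a chart for $Y$.

Finally, let $Z$ and $Z'$ be charts for $Y$. For each point $P$, a rescaling $\sigma_P$ takes $Z[P]$ to $Z'[P]$. By~\ref{cl:rigid}, the rescalings $\sigma_P$ and $\sigma_{P'}$ agree at $u$ when $u\notin PP'$. For any two points $P,P'$ avoiding $u$, a point $Q\not\subseteq\cl(PP'\cup\{u\})$ satisfies $u\notin PQ$ and $u\notin P'Q$. Hence a single rescaling takes every $Z[P]$ to $Z'[P]$, and so takes $Z=Z[P_1]+Z[P_2]$ to $Z'$. This proves~\ref{cl:chart}.

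Let $N$ be the matroid represented by a chart for $\cl(\emptyset)$. Each flat of $M|D_0$ has the same rank in $N$ as in $M$, so $r_N(X)\le r_M(X)$ for all $X\subseteq D_0$. By~\ref{cl:rigid}, each flat of $M|D_0$ is also a flat of $N|D_0$, so every independent set of $M|D_0$ is independent in $N$. Therefore $M|D_0=N|D_0$.
\end{proof}

When the last hypothesis of Lemma~\ref{lem:glue} fails, we obtain a nonrepresentable minor of small rank. We next show that such minors cannot accumulate, using the stacks of Geelen and Nelson. Given an ordered partition $(X_1,\dots,X_h)$ of the ground set of a matroid $S$, the \emph{layers} of $S$ are the matroids $(S/(X_1\cup\dots\cup X_{i-1}))|X_i$. We call $S$ a \emph{$(q,h,t)$-stack} if it has such a partition in which every layer has rank at most $t$ and is not $\GF(q)$-representable.

An elementary projection of $S$ replaces each layer by a quotient of that layer, and the ranks of the layers sum to $r(S)$. Consequently, an elementary projection or lift changes at most one layer.

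\begin{lemma}\label{lem:stack}
For all integers $s,g\ge2$ and $d,t\ge0$ and each prime power $q$, there is an integer $h$ such that the following holds for all sufficiently large $m$. Let $M\in\cB(s)$ be $d$-round with no $\PG(g-1,q')$-minor for $q'>q$. If $D_0$ is a flat of corank $m$ such that $M/D_0$ has a $\PG(m-1,q)$-restriction, then $M|D_0$ has no $(q,h,t)$-stack minor.
\end{lemma}
\begin{proof}
Take $k$ from Theorem~\ref{thm:perturb}, and let $h=k+s$ and $g'=\max\{g,ht+d+1\}$. Take $c$ from Theorem~\ref{thm:growth} for $s$, $g'$, and $q$. Let $m\ge s$ be large enough that
\[
q^{m-s}>4^{sht}\,c\,(q-\tfrac12)^{m+s}.
\]

Suppose that $M|D_0$ has a $(q,h,t)$-stack minor. For some $C\subseteq D_0$, the matroid $N=M/C$ has such a stack $N|X$ with $\cl_N(X)=D_0$. Then $r_N(X)\le ht$ and $N/X=M/D_0$, so $\tau_{s-1}(N)\ge\tau_{s-1}(\PG(m-1,q))\ge q^{m-s}$.

Let $B$ be a basis of $N/X$. The matroid $N/B$ has rank at most $ht$, so it is covered by at most $4^{sht}$ sets of rank less than $s$. Hence $N$ has a flat $G\supseteq B$ of rank less than $m+s$ with $\tau_{s-1}(N|G)\ge4^{-sht}q^{m-s}$. By Theorem~\ref{thm:growth}, $N|G$ has a $\PG(g'-1,q')$-minor with $q'\ge q$, and our hypothesis forces $q'=q$. Choose $C'\subseteq G$ such that $N/C'$ has a $\PG(g'-1,q)$-restriction with ground set $P$. Since
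\[
r_N(G)+r_N(X)-r_N(G\cup X)\le s-1,
\]
contracting $C'$ lowers the rank of $X$ by at most $s-1$. So it changes at most $s-1$ layers of the stack.

Now contract elements outside $\cl(P)\cup\cl(X)$, one at a time, until none remain, and call the result $N'$. This changes neither the restriction to $P$ nor the restriction to $X$. If $P$ did not span $N'$, then $\cl_{N'}(X)$ would contain a cocircuit of rank at most $ht<r(N')-d$, contrary to $d$-roundness. Thus Theorem~\ref{thm:perturb} applies to $N'$. The resulting lifts and projections change at most $k$ more layers. As $h>k+s-1$, some original layer is a minor of a $\GF(q)$-representable matroid, a contradiction.
\end{proof}

\section{Critical numbers from dense subgroups}\label{sec:critical}

Throughout this section, $V$ is a finite vector space over $\GF(q)$, and $X\subseteq V-\{0\}$ is closed under multiplication by nonzero scalars. We write $M(X)$ for the corresponding simple matroid. A \emph{subgroup} is an additive subgroup of $V$, and a subgroup $U$ is \emph{$m$-dense} if $|U|\le m|U\cap X|$. We begin with an additive counterpart of Lemma~\ref{lem:round-cover}.

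\begin{lemma}\label{lem:dense-cover}
For each prime power $q$ and integer $n\ge2$, there is an integer $m$ such that, if $M(X)$ has no rank-$n$ independent flat, then $X$ is covered by at most $m$ subgroups, each of which is $m$-dense.
\end{lemma}
\begin{proof}
All constants depend only on $q$ and $n$. We construct families $\cU_1=\emptyset,\cU_2,\dots$ of subgroups, with $|\cU_i|\le(i-1)q$, each closed under multiplication by nonzero scalars. Suppose that $i\le n$ and that $R_i=X-\bigcup\cU_i$ is nonempty.

\begin{sublemma}\label{cl:subgroup}
For a constant $c>0$, there is a subgroup $U_i$ with $|U_i\cap R_i|\ge c|R_i|$ such that either $|U_i|\le|R_i|/c$ or $U_i$ contains a member of $\cU_i$ with index at most $q$.
\end{sublemma}

If $|R_i|\le2nq^n$, take the subgroup generated by one element of $R_i$. Otherwise, $n$ random elements of $R_i$ are linearly independent with probability at least $1/2$. When they are, $X$ contains a linear combination of them with at least two nonzero coefficients. Choose the most popular coefficient vector, scale two of the variables, and fix the others. This gives a vector $w$ such that $x+y+w\in X$ for at least $|R_i|^2/(2q^n)$ pairs $(x,y)\in R_i^2$.

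If at least half of these sums lie in $\bigcup\cU_i$, then some coset of a member of $\cU_i$ contains a constant proportion of $R_i$, and we let $U_i$ be generated by that coset. If not, then at least half lie in $R_i$. By the Cauchy--Schwarz inequality, $R_i$ has at least $|R_i|^3/(16q^{2n})$ solutions to $x+y=x'+y'$, and Theorem~\ref{thm:bsg} applies. This proves~\ref{cl:subgroup}.

Let $\eta=c/(nq^{n+1})$. For each $G$ that is a member of $\cU_i$ or a nonzero scalar multiple of $U_i$, let $G'$ be generated by $G$ and all cosets of $G$ that contain at least $\eta|R_i|$ elements of $R_i$. Then $G$ has index at most $q^{1/\eta}$ in $G'$. Let $\cU_{i+1}$ consist of the subgroups $G'$. By induction, all these subgroups are $m$-dense for a constant $m$, so we are done if some $R_i$ with $i\le n$ is empty.

Suppose otherwise. For $i=n+1,\dots,1$, we construct a subspace $S_i$ of dimension $n+1-i$ that meets each member of $\cU_i$ only in $0$, and for which $S_i\cap X$ consists of the nonzero multiples of a basis of $S_i$. The existence of $S_1$ is a contradiction.

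Let $S_{n+1}=\{0\}$, and suppose that $S_{i+1}$ has been constructed. If $v\in S_{i+1}-\{0\}$ and $G\in\cU_i\cup\{U_i\}$, then $v\notin G'$, so each of the cosets $G+v$ and $G-v$ contains fewer than $\eta|R_i|$ elements of $R_i$. There are fewer than $nq^{n+1}$ pairs $(v,G)$. Hence some $x\in U_i\cap R_i$ satisfies $x+v\notin R_i\cup\bigcup\cU_i$ for all nonzero $v\in S_{i+1}$. Since $X$ and $\cU_i$ are closed under scaling, the span of $S_{i+1}$ and $x$ is a suitable $S_i$.
\end{proof}

The next lemma uses a standard energy increment, of the kind found in Green's arithmetic regularity lemma~\cite{Green}.

\begin{lemma}\label{lem:energy}
Let $m\ge1$, and suppose that $M(X)$ is triangle-free. Every $m$-dense subgroup $U$ has a subgroup $U^-$, of index bounded in terms of $q$ and $m$, with the following property. If $U_0,\dots,U_L$ are $m$-dense and $U_{i+1}\subseteq U_i^-$ for each $i<L$, then $L\le2mq$.
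\end{lemma}
\begin{proof}
Let $\delta=1/(mq)$. By Parseval's identity, at most $4m/\delta^2$ characters of $U$ have an average over $U\cap X$ of modulus at least $\delta/2$. Let $U^-$ be the intersection of their kernels.

Let $D$ be a maximal set of pairwise nonproportional vectors in $U_0\cap X$, so $|D|\ge\delta|U_0|$. For $u\in U_0$, let $f(u)=|D\cap(D+u)|/|D|$. Since $M(X)$ is triangle-free, $f$ vanishes on $U_0\cap X$. As $f$ is an autocorrelation, we have $f=\sum_\chi\mu(\chi)\chi$, where the sum is over the characters of $U_0$ and $\mu\ge0$. Here $\sum_\chi\mu(\chi)=f(0)=1$, and the trivial character has weight $|D|/|U_0|\ge\delta$.

For a subgroup $U\subseteq U_0$, let $e(U)$ be the total weight of the characters that are trivial on $U$. Then $\delta\le e(U)\le1$. Averaging $f$ over $U_i\cap X$ gives
\[
0\ge e(U_i)-\bigl(e(U_i^-)-e(U_i)\bigr)-\delta/2.
\]
Hence $e(U_{i+1})\ge e(U_i^-)\ge e(U_i)+\delta/2$, and so $L\le2/\delta$.
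\end{proof}

\begin{lemma}\label{lem:critical}
If $M(X)$ is triangle-free and has no rank-$n$ independent flat, then its critical number is bounded in terms of $q$ and $n$.
\end{lemma}
\begin{proof}
Let $p$ be the characteristic. Every additive map $V\to\GF(p)$ is the trace of a linear functional, so its kernel contains a subspace of codimension at most one. It follows that, if a subgroup $U'$ has index $j$ in a subgroup $U$, then some subspace $W$ of codimension at most $\log_2j$ satisfies $W\cap U\subseteq U'$.

Take $m$ from Lemma~\ref{lem:dense-cover}, and define $U^-$ by Lemma~\ref{lem:energy} for $m^2$-dense subgroups. We construct subspaces $W_i$, of codimension bounded in terms of $q$, $n$, and $i$, together with families $\cU_i$ of at most $m$ subgroups that are $m^2$-dense and cover $X\cap W_i$. Let $W_0=V$, and take $\cU_0$ from Lemma~\ref{lem:dense-cover}.

Given $W_i$ and $\cU_i$, choose a subspace $W\subseteq W_i$ of bounded codimension with $W\cap U\subseteq U^-$ for every $U\in\cU_i$. Since $M(X\cap W)$ is a flat of $M(X)$, we can cover $X\cap W$ by at most $m$ subgroups $T\subseteq W$, each $m$-dense. For each $T$, some $U_T\in\cU_i$ contains at least $|T\cap X|/m$ elements of $T\cap X$. Then $T\cap U_T$ is $m^2$-dense, has index at most $m^2$ in $T$, and lies in $U_T^-$. Let $\cU_{i+1}$ consist of the subgroups $T\cap U_T$. Choose $W_{i+1}\subseteq W$ of bounded codimension with $W_{i+1}\cap T\subseteq T\cap U_T$ for every $T$.

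By Lemma~\ref{lem:energy}, the family $\cU_i$ is empty for $i=2m^2q+1$. The corresponding $W_i$ is disjoint from $X$.
\end{proof}

A hyperplane of $V$ need not be spanned by elements of $X$, so one more step is needed to obtain cocircuits.

\begin{lemma}\label{lem:cocircuits}
If $M(X)$ has no rank-$n$ independent flat and has critical number at most $k$, then it is covered by a number of cocircuits bounded in terms of $q$, $n$, and $k$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:dense-cover}, it suffices to cover the flat $F$ spanned by $U\cap X$, where $U$ is $m$-dense. Let $A$ be a maximal set of pairwise nonproportional vectors in $U\cap X$, so $|A|\ge|U|/(mq)$. A subset of $A$ of size at least $\varepsilon|A|$ generates a subgroup of index at most $mq/\varepsilon$ in $U$. It therefore spans a flat of corank at most $\log_2(mq/\varepsilon)$ in $F$.

Let $W$ be a subspace of codimension at most $k$ that is disjoint from $X$. Some coset $w+W$, with $w\notin W$, contains a set $A_1\subseteq A$ of size at least $q^{-k}|A|$. If $|A_1|=1$, then $F$ has bounded rank, and the fundamental cocircuits of a basis cover it.

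Otherwise, a random linear functional separates each pair of distinct vectors with probability at least $1/2$. So some functional separates at least $|A_1|^2/4$ ordered pairs in $A_1$, and hence takes two distinct values on at least $|A_1|/(4q^2)$ elements of $A_1$ each. The linear spans of these two subsets of $w+W$ intersect only inside $W$. Thus $F$ has two disjoint flats of bounded corank. Each is an intersection of boundedly many hyperplanes of $F$, and the complements of these hyperplanes cover $F$.
\end{proof}

\section{The proofs of the covering theorems}\label{sec:proofs}

Fix $s\ge2$. We define $w(M)$ for simple matroids $M$ by recursion on rank. If $M$ is tame, let $w(M)=1$. Otherwise, let $w(M)$ be the least of the numbers $w(H)+1$, where $H$ is a hyperplane, and the numbers $\sum_iw(F_i)$, where the $F_i$ are proper flats that cover $M$. Thus $w(M)\le w(F)+r(M)-r(F)$ for every flat $F$, and in particular $w(M)\le r(M)+1$. Theorem~\ref{thm:structure} is a consequence of the following statement.

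\begin{theorem}\label{thm:detailed}
For all integers $s,n\ge2$, the function $w$ is bounded on $\cB(s,n)$.
\end{theorem}
\begin{proof}
For integers $q\ge1$ and $g\ge2$, let $\cC(q,g)$ consist of the members of $\cB(s,n)$ with no $\PG(g-1,q')$-minor for any prime power $q'>q$. By Theorem~\ref{thm:ge}, we have $\cB(s,n)=\cC(2s-1,s)$, and $w$ is bounded on each $\cC(1,g)$.

Suppose that the theorem fails. Choose $q$ least such that $w$ is unbounded on $\cC=\cC(q,g)$ for some $g$. Then $q$ is a prime power and $q<2s$. Let $d=d_{\ref{lem:round-cover}}(n)$, $m_0=2d+3$, and $t=m_0+3$. Take $h$ and $m\ge\max\{g,m_0\}$ from Lemma~\ref{lem:stack}. We use two reductions.

First, Lemma~\ref{lem:round-cover} gives $w(M)\le n(d+\max_Fw(F))$, where $F$ ranges over the $d$-round flats of $M$. So, in a subclass of $\cC$ that is closed under taking flats, it suffices to bound $w$ on the $d$-round members. Second, a member of $\cC$ with no $\PG(m-1,q)$-minor lies in $\cC(q-1,m)$, on which $w$ is bounded by the choice of $q$.

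\begin{sublemma}\label{cl:height}
For each $j\ge0$, the function $w$ is bounded on the members of $\cC$ with no $(q,j,t)$-stack minor.
\end{sublemma}

This is vacuous for $j=0$, and we use induction on $j$. By the two reductions, we need only consider a $d$-round matroid $M$ with a $\PG(m-1,q)$-minor. It has a flat $D_0$ of corank $m_0$ such that $M/D_0$ has a $\PG(m_0-1,q)$-restriction. If $M|D_0$ is $\GF(q)$-representable, then $w(M)\le m_0+1$.

Otherwise, Lemma~\ref{lem:glue} gives a flat $D$ of corank at most $t$ such that $M/D$ is not $\GF(q)$-representable. Then $M|D$ has no $(q,j-1,t)$-stack minor. Indeed, such a minor would be a spanning restriction of some $(M|D)/C$, and appending $E(M)-D$ as a last layer would give a $(q,j,t)$-stack minor of $M$. Since $w(M)\le w(D)+t$, the induction hypothesis proves~\ref{cl:height}.

Finally, let $M\in\cC$ be $d$-round with a $\PG(m-1,q)$-minor. Choose a flat $D_0$ of corank $m$ such that $M/D_0$ has a $\PG(m-1,q)$-restriction. By Lemma~\ref{lem:stack}, $M|D_0$ has no $(q,h,t)$-stack minor. So~\ref{cl:height} bounds $w(D_0)$, and hence $w(M)$. By the two reductions, $w$ is bounded on $\cC$, a contradiction.
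\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:structure}]
Let $\rho(M)$ be the largest rank of a tame flat of $M$. We claim that $M$ is a union of at most $w(M)$ cocircuits and tame flats, and that $r(M)\le w(M)\rho(M)$. Both statements hold when $M$ is tame. They are preserved by the two steps in the definition of $w$, because cocircuits of flats extend to cocircuits, rank is subadditive, and $\rho(M)\ge1$ when $r(M)\ge1$. The result now follows from Theorem~\ref{thm:detailed}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $s=\max\{2,a,b-a\}$, and let $M\in\cB(s,n)$ be triangle-free. By Theorem~\ref{thm:structure}, $M$ is a union of boundedly many cocircuits and tame flats. Each of these flats is triangle-free, has no rank-$n$ independent flat, and is representable over one of finitely many fields. By Lemmas~\ref{lem:critical} and~\ref{lem:cocircuits}, it is covered by boundedly many of its own cocircuits, and these extend to cocircuits of $M$.
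\end{proof}

\section{Further consequences}\label{sec:consequences}

\subsection{Reduction to finite fields}

In the last proof, the absence of triangles served only to bound the critical numbers of tame flats. Theorem~\ref{thm:structure} and Lemma~\ref{lem:cocircuits} therefore carry any such bound from representable matroids over to $\cB(s,n)$.

\begin{corollary}\label{cor:transfer}
Let $M\in\cB(s,n)$. Suppose that every tame flat of $M$ has a representation, over a field of order less than $2s$, with critical number at most $k$. Then $M$ is covered by a number of cocircuits bounded in terms of $s$, $n$, and $k$.
\end{corollary}

\subsection{Independent sets in larger subspaces}

Let $V$ be a binary vector space. A set $X\subseteq V-\{0\}$ is \emph{$I_{n,t}$-free} if no $t$-dimensional subspace meets $X$ in a linearly independent set of size $n$. Nelson and Nomoto~\cite{NNo-I1t} conjectured the following and proved it for $n=1$.

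\begin{corollary}\label{cor:nelson-nomoto}
For all integers $1\le n\le t$, the triangle-free $I_{n,t}$-free binary matroids have bounded critical number.
\end{corollary}
\begin{proof}
Apply Lemma~\ref{lem:energy} with $m=2^t$, starting from $V$ and repeatedly replacing $U$ by $U^-$. We reach a subspace $W$ of bounded codimension with $|X\cap W|<2^{-t}|W|$. We may assume that $\dim W>t$. By Lemma~\ref{lem:critical}, we may also assume that $W$ has an $n$-dimensional subspace $S$ such that $S\cap X$ is a basis of $S$; when $n=1$, this only requires $X\cap W\ne\emptyset$.

A random $t$-dimensional subspace of $W$ containing $S$ contains each vector of $W-S$ with probability at most $2^t/|W|$. So one such subspace contains no element of $X-S$, contrary to $X$ being $I_{n,t}$-free.
\end{proof}

\medskip
\noindent\textbf{AI declaration.} This paper was written by Claude, an AI system. Its proofs have not been independently checked.

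\end{document}
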